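# A complex surface has at most two Kodaira fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Salter and Catanese asked whether a compact complex surface can have three distinct Kodaira fibrations. We prove that it cannot. More generally, a compact complex surface carries at most two nonsingular transversely hyperbolic foliations. Consequently every finite cover of an Atiyah–Kodaira manifold is a surface bundle over a surface in exactly two ways. The proof rests on a structure theorem: the ramification curve of every double Kodaira fibration is smooth and étale over both bases. We also treat two smooth counterparts of the question. The maximal number of fiberings of a 4-manifold grows exactly exponentially with the Euler characteristic, and there are 4-manifolds of nonzero signature with arbitrarily many fiberings.

## 1. Introduction

Manifolds are connected, and a *complex surface* is a compact complex manifold of dimension two. A *fibering* of a closed smooth 4-manifold $E$ is a smooth bundle $p:E\to B$ whose base and fiber are closed orientable surfaces of genus at least 2. Following Salter [Sa], two fiberings are *equivalent* if their fiber subgroups $\ker p_*\subset\pi_1E$ are equal. Write $\operatorname{Fib}(E)$ for the number of equivalence classes.

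A *Kodaira fibration* is a holomorphic submersion from a complex surface onto a curve that has connected fibers and is not holomorphically locally trivial. Its base and fiber have genus at least 2. Two holomorphic fiberings are equivalent exactly when they have the same fibers, because a nonconstant holomorphic map between compact hyperbolic curves is nontrivial on $\pi_1$.

### The questions and previous results

The original examples of Kodaira [Kod] and Atiyah [At] have two Kodaira fibrations. Johnson [Jo] proved that $\operatorname{Fib}(E)$ is always finite. Salter [Sa] constructed 4-manifolds with arbitrarily many fiberings, but they have signature zero and admit no complex structure. He posed the following problems.

1. Can a complex surface have three or more fiberings? Can a 4-manifold of nonzero signature? [Sa, Question 3.3]
2. Can an Atiyah–Kodaira manifold, or a finite cover of one, have a third fibering? [Sa, Question 3.4]
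3. How does $N(d)=\max\{\operatorname{Fib}(E):\chi(E)\le 4d\}$ grow? [Sa, Problem 3.2]

Independently, Catanese [Ca, Question 10] asked how many Kodaira fibrations an algebraic surface can have, and whether it can have three.

Chen [Ch] proved that $\operatorname{Fib}=2$ for a classical Atiyah–Kodaira manifold and for finite covers of products. See also Salter–Tshishiku [ST] on Atiyah–Kodaira manifolds. The strongest general restriction is due to Llosa Isenrich and Py [LP, Theorem 2]: if $S$ has three distinct Kodaira fibrations $S\to C_i$, then the image of $\pi_1S$ in $\pi_1C_1\times\pi_1C_2\times\pi_1C_3$ has finite index. To our knowledge, no bound on the number of Kodaira fibrations independent of the surface was known.

For the third problem, Salter proved $N(6n-2)\ge 2^n$. Building on arguments of Johnson and Hillman, he also proved $\operatorname{Fib}(E)\le\sigma_0(d)(d+1)^{2d+6}$ when $\chi(E)=4d$, where $\sigma_0$ counts divisors. This left open whether $N(d)$ grows superexponentially.

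### New results

A nonsingular holomorphic foliation is *transversely hyperbolic* if it is defined by local holomorphic submersions to the unit disc $\mathbb D$ that differ by elements of $\operatorname{Aut}(\mathbb D)$. The fibers of a holomorphic submersion onto a curve of genus at least 2 form such a foliation.

**Theorem A.** *A complex surface carries at most two nonsingular transversely hyperbolic holomorphic foliations. In particular, it has at most two Kodaira fibrations.*

**Corollary B.**

1. *If a closed smooth 4-manifold $E$ is homotopy equivalent to a complex surface, then $\operatorname{Fib}(E)\le2$.*
2. *If $S$ has two distinct Kodaira fibrations, for example if $S$ is an Atiyah–Kodaira surface, then every finite unramified cover of $S$ has exactly two fiberings.*
3. *A surface of general type carries at most two nonsingular holomorphic foliations.*

The proof uses the following description of surfaces with two fibrations.

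**Theorem C.** *Let $f_i:S\to C_i$, $i=1,2$, be inequivalent holomorphic fiberings of a complex surface. Let $R=\sum_Z(n_Z-1)Z$ be the ramification divisor of $(f_1,f_2):S\to C_1\times C_2$. Then the components $Z$ are smooth, pairwise disjoint, and étale over both $C_1$ and $C_2$. The signature of $S$ is*
$$\sigma(S)=\frac13\sum_Z\Big(n_Z-\frac1{n_Z}\Big)\big(2g(Z)-2\big).$$
*If $f_1$ is a Kodaira fibration, then $C_1$ and $C_2$ have a common finite étale cover.*

Catanese and Rollenske [CR] studied *double étale* Kodaira fibrations, for which the branch curve in $C_1\times C_2$ is assumed to be smooth and étale over both factors. Theorem C says that the corresponding property of the ramification curve in $S$ always holds.

In the smooth category we prove the following.

**Theorem D.** *A closed 4-manifold has fewer than $2^{2g+1}$ inequivalent fiberings with fiber genus $g$. For every integer $d\ge1$,*
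$$2^{d/2}\le N(d)<11\cdot4^d .$$

**Theorem E.** *There are closed oriented 4-manifolds $E'_n$, $n\ge1$, all with the same nonzero signature, such that $\chi(E_n')=O(n)$ and $\operatorname{Fib}(E'_n)\ge2^n$.*

These results answer Catanese's question and the first two problems above, and they show that $\log N(d)=\Theta(d)$. We do not determine the exact exponential rate. The main new content of Theorem D is the upper bound. The lower bound and Theorem E are variations on Salter's construction.

### Idea of the proof of Theorem A

Along the curve where two of the foliations are tangent, their transverse hyperbolic metrics must agree. This forces a rigid local normal form (§3).

Given three foliations, the linear relations among their conormal directions form a line bundle $M$. The normal form has two consequences (§4). First, $M^2<0$. Second, $M$ is the conormal bundle of a fourth nonsingular foliation, which has constant cross-ratio with the given three. Bott's vanishing theorem then gives $M^2=0$, a contradiction.

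## 2. Preliminaries

Let $S$ be a complex surface. We write line bundles and divisors additively, and a product of two of them denotes the intersection number of their first Chern classes.

A nonsingular holomorphic foliation on $S$ is the same thing as a holomorphic line subbundle of $\Omega^1_S$, its *conormal bundle*. Integrability is automatic in dimension two, so such a subbundle is locally spanned by $dw$ for a holomorphic submersion $w$.

**Lemma 2.1** (Bott [Bo]). *Every holomorphic line subbundle $M\subset\Omega^1_S$ satisfies $M^2=0$.*

*Proof.* Cover $S$ by open sets on which $M$ has a frame $dw_\alpha$. On an overlap $dw_\beta=k\,dw_\alpha$, and differentiating gives $dk\wedge dw_\alpha=0$. So $dk/k$ is a multiple of $dw_\alpha$.

Use a partition of unity to patch the local connections for which the frames $dw_\beta$ are parallel. In the frame $dw_\alpha$, the resulting connection form is $\psi\,dw_\alpha$ for a smooth function $\psi$. The curvature $d\psi\wedge dw_\alpha$ has square zero. ∎

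Now let $\mathcal F$ be a transversely hyperbolic foliation with conormal bundle $L$. Fix a defining family of local submersions to $\mathbb D$. A *hyperbolic coordinate* for $\mathcal F$ is a local function obtained by composing one of these with an element of $\operatorname{Aut}(\mathbb D)$. The germ of a hyperbolic coordinate vanishing at a given point is unique up to a rotation.

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a hyperbolic coordinate $z$, set
$$\varphi=-2\log(1-|z|^2),\qquad \omega=dd^c\varphi=\frac i\pi\,\frac{dz\wedge d\bar z}{(1-|z|^2)^2}.$$
By invariance of the Poincaré metric, $\|dz\|^2=e^{-\varphi}$ defines a Hermitian metric on $L$. Its Chern form is the globally defined semipositive form $\omega$. Therefore
$$L^2=0,\qquad L\cdot D\ge0\quad\text{for every effective divisor }D. \tag{1}$$
If $\mathcal F_1\neq\mathcal F_2$ are two such foliations, then $\omega_1\wedge\omega_2$ is nonnegative, and it is positive wherever they are transverse. Hence
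$$L_1\cdot L_2>0. \tag{2}$$

## 3. Two foliations

Let $\mathcal F_1\ne\mathcal F_2$ be nonsingular transversely hyperbolic foliations on $S$. Their *tangency divisor* $R$ is defined locally by $dz_1\wedge dz_2=0$, so
$$K_S=L_1+L_2+R. \tag{3}$$
Its support $|R|$ is the set of points at which $L_1$ and $L_2$ coincide in $\Omega_S^1$.

**Lemma 3.1.** *No irreducible component of $R$ is everywhere tangent to $\mathcal F_1$ or to $\mathcal F_2$.*

*Proof.* Such a component $Z$ would be tangent to both foliations, so it would be a compact leaf of both. At each point of $Z$, a hyperbolic coordinate $z_i$ vanishing at that point is a local equation for $Z$, and the germ of $|z_i|$ does not depend on its choice. These germs patch to continuous functions $\delta_1,\delta_2$ on a compact neighborhood $V$ of $Z$, vanishing exactly on $Z$.

For all small $\varepsilon>0$, the set $Y_\varepsilon=\{\delta_2=\varepsilon\}$ is a nonempty compact subset of the interior of $V$. Choose a point of $Y_\varepsilon$ where $\delta_1|_{Y_\varepsilon}$ is maximal. A small disc around this point in its $\mathcal F_2$-leaf lies in $Y_\varepsilon$. By the maximum modulus principle, $z_1$ is constant on the disc, so the disc lies in $|R|$.

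Varying $\varepsilon$ gives uncountably many disjoint holomorphic discs in the curve $|R|$. This is impossible. ∎

The next proof is the usual uniqueness argument for hyperbolic metrics with prescribed cone points (compare [He]), applied to the tangency curve.

**Lemma 3.2.** *At every point of $|R|$, the forms $\omega_1$ and $\omega_2$ are equal as forms on $S$.*

*Proof.* At points of $|R|$ we have an equality of covectors $dz_2=\mu\,dz_1$ with $\mu\neq0$. Here $\mu$ is the restriction of a local holomorphic function: in coordinates $(z_1,t)$ it is $\partial z_2/\partial z_1$. Thus, at points of $|R|$,
$$\omega_2=e^u\omega_1,\qquad u=\log|\mu|^2+\varphi_2-\varphi_1 .$$
The first equation shows that $u$ is a globally defined function on $|R|$.

Let $\nu:\widetilde Z\to S$ be the normalization of a component of $R$. The pullback of $u$ to the compact curve $\widetilde Z$ is smooth, and
$$dd^cu=\nu^*\omega_2-\nu^*\omega_1=(e^u-1)\,\nu^*\omega_1 .$$
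Multiplying by $u$ and applying Stokes' theorem gives
$$\int_{\widetilde Z}u(e^u-1)\,\nu^*\omega_1=-\frac1{2\pi}\int_{\widetilde Z}i\,\partial u\wedge\bar\partial u\le0 .$$
By Lemma 3.1, $\nu^*\omega_1$ is positive outside a finite set. Since $u(e^u-1)>0$ whenever $u\ne0$, we conclude that $u\equiv0$. ∎

**Proposition 3.3** (normal form). *Let $p\in|R|$, and let $z_1$ be a hyperbolic coordinate for $\mathcal F_1$ with $z_1(p)=0$. There is a unique germ of hyperbolic coordinate $z_2$ for $\mathcal F_2$ with $z_2(p)=0$ and $dz_2(p)=dz_1(p)$. Moreover, there are an integer $n\ge2$ and holomorphic coordinates $(x,y)$ centered at $p$ in which*
$$z_1=x,\qquad z_2=x+y^n .$$
*In particular, near $p$ the curve $|R|=\{y=0\}$ is smooth and transverse to both foliations.*

*Proof.* Choose any hyperbolic coordinate $z_2$ vanishing at $p$. Lemma 3.2 gives $|\mu(p)|=1$, so a unique rotation of $z_2$ achieves $\mu(p)=1$. This proves the first assertion.

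*Step 1: $z_2-z_1$ vanishes on $|R|$ near $p$.* Let $\beta$ parametrize a local branch of $|R|$ by a disc, with $\beta(0)=p$. Put $a_i=z_i\circ\beta$. By Lemma 3.1, $a_1$ is nonconstant. By Lemma 3.2, $a_1$ and $a_2$ pull the Poincaré metric back to the same form.

Near a point where $a_1'\neq0$, the map $a_2\circ a_1^{-1}$ is therefore a holomorphic local isometry of $\mathbb D$. It is thus the restriction of some $\gamma\in\operatorname{Aut}(\mathbb D)$, and by the identity theorem $a_2=\gamma\circ a_1$ on the whole disc.

Since $a_1(0)=a_2(0)=0$, we get $a_2=\lambda a_1$ for a constant $\lambda$. Also $a_2'=(\mu\circ\beta)\,a_1'$, so $\mu\circ\beta\equiv\lambda$. Hence $\lambda=\mu(p)=1$.

*Step 2: counting zeros.* Take coordinates $(x,t)$ centered at $p$ with $x=z_1$, and put $H=z_2-z_1$. Then $R$ is defined by $\partial_tH=0$. By Lemma 3.1, $H(0,t)$ is not identically zero. Let $n\ge2$ be its order at $t=0$.

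Fix a small disc $|t|<r$. By Rouché's theorem, for small $x$ the functions $H(x,\cdot)$ and $\partial_tH(x,\cdot)$ have exactly $n$ and $n-1$ zeros in this disc, counted with multiplicity.

Suppose $H(x,\cdot)$ has $k$ distinct zeros there. These account for exactly $n-k$ zeros of $\partial_tH(x,\cdot)$. By Step 1, $\partial_tH(x,\cdot)$ has no other zeros. Hence $k=1$.

The Weierstrass polynomial of $H$ is therefore $(t-\eta(x))^n$. The function $\eta$ is holomorphic because $-n\eta$ is a coefficient of this polynomial. Thus $H=U\cdot(t-\eta(x))^n$ for a unit $U$, and we take $y=U^{1/n}(t-\eta(x))$. ∎

**Proof of Theorem C.** The ramification divisor of $(f_1,f_2)$ is the tangency divisor of the two foliations by fibers. By Proposition 3.3, its components are smooth, pairwise disjoint, and étale over both bases.

For a component $Z$, put $\rho_Z=2g(Z)-2$. Since $L_i=f_i^*K_{C_i}$, we have $L_i\cdot Z=\rho_Z$. Adjunction and (3) give $\rho_Z=2\rho_Z+n_ZZ^2$, so $Z^2=-\rho_Z/n_Z$.

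Since $L_1$ is a subbundle of $\Omega_S^1$, we have $c_2(S)=L_1\cdot(K_S-L_1)=L_1\cdot L_2+L_1\cdot R$. Hence
$$3\sigma(S)=K_S^2-2c_2(S)=2L_2\cdot R+R^2=\sum_Z\Big(2(n_Z-1)-\frac{(n_Z-1)^2}{n_Z}\Big)\rho_Z,$$
which is the stated formula.

If $R=0$, then $(f_1,f_2)$ is a finite étale cover, and $f_1$ is holomorphically locally trivial. So if $f_1$ is a Kodaira fibration, $R$ has a component. That component is a common finite étale cover of $C_1$ and $C_2$. ∎

## 4. Three foliations

Suppose that $\mathcal F_1,\mathcal F_2,\mathcal F_3$ are pairwise distinct nonsingular transversely hyperbolic foliations on $S$. Let $R_{ij}$ be the tangency divisor of $\mathcal F_i$ and $\mathcal F_j$. Each $|R_{ij}|$ is a smooth curve, possibly disconnected or empty. Let
$$T=|R_{12}|\cap|R_{23}|\cap|R_{31}|$$
be the set where all three foliations are tangent.

**Lemma 4.1.** *Near any point of $T$, the three curves $|R_{ij}|$ coincide. Thus $T$ is a union of connected components of each $|R_{ij}|$.*

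*Proof.* Let $p\in T$. By Proposition 3.3, we may choose hyperbolic coordinates $z_1,z_2,z_3$ that vanish at $p$ and have the same differential there. Applying the proposition to each pair gives
$$z_1-z_2=u^a,\qquad z_2-z_3=v^b,\qquad z_3-z_1=w^c,\qquad a,b,c\ge2.$$
Here $u,v,w$ are local equations of the three tangency curves, with nonzero differentials at $p$. They are prime elements of the unique factorization domain $\mathcal O_{S,p}$, and
$$u^a+v^b+w^c=0 .$$

By symmetry assume $a\le b\le c$. Comparing orders of vanishing at $p$ gives $a=b$. Therefore
$$-w^c=\prod_{\zeta^a=-1}(u-\zeta v).$$
Each factor is a nonunit dividing $w^c$, so it is divisible by $w$. There are at least two values of $\zeta$, so $w$ divides both $u$ and $v$. Hence $u,v,w$ agree up to units. ∎

Let $M$ be the kernel of the sheaf homomorphism
$$L_1\oplus L_2\oplus L_3\longrightarrow\Omega_S^1,\qquad(\xi_1,\xi_2,\xi_3)\longmapsto\xi_1+\xi_2+\xi_3 .$$
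It has rank one.

**Lemma 4.2.** *$M$ is a line subbundle of $L_1\oplus L_2\oplus L_3$. For $\{i,j,k\}=\{1,2,3\}$, the projection $\alpha_i:M\to L_i$ has no zeros outside $|R_{jk}|$.*

*Proof.* Write $dz_i\wedge dz_j=J_{ij}\,\eta$, where $\eta$ is a local frame of $K_S$. Then
$$J_{23}\,dz_1+J_{31}\,dz_2+J_{12}\,dz_3=0 .$$
At a point outside $T$, some $J_{ij}$ is a unit. At a point of $T$, Lemma 4.1 shows that each $J_{ij}$ is a unit times a power of a local equation of $T$. After we divide the relation by the smallest of these powers, one of its coefficients is again a unit.

In both cases we obtain a local section of $M$ that is nowhere zero as a section of $L_1\oplus L_2\oplus L_3$. Since $M$ has rank one, this section generates $M$. Its $i$-th coefficient divides $J_{jk}$, which proves the second assertion. ∎

Regard the $\alpha_i$ as homomorphisms $M\to\Omega^1_S$. They satisfy
$$\alpha_1+\alpha_2+\alpha_3=0, \tag{4}$$
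and by Lemma 4.2 they have no common zero. By (4), *no two of them have a common zero*.

**Lemma 4.3.** $M^2<0$.

*Proof.* Let $D_i$ be the zero divisor of $\alpha_i:M\to L_i$, so that $L_i=M+D_i$. The divisors $D_1$ and $D_2$ are disjoint. Hence
$$0=D_1\cdot D_2=L_1\cdot L_2-M\cdot L_1-M\cdot L_2+M^2 .$$
By (1), $M\cdot L_i=(L_i-D_i)\cdot L_i=-L_i\cdot D_i\le0$. Together with (2), this gives
$$M^2=-L_1\cdot L_2-L_1\cdot D_1-L_2\cdot D_2<0 .\qquad∎$$

**Lemma 4.4.** *For all but finitely many $\lambda\in\mathbb C$, the homomorphism*
$$\theta_\lambda=\alpha_1+\lambda\alpha_2:M\to\Omega^1_S$$
*is nowhere zero.*

*Proof.* Let $\lambda\ne0,1$, and suppose that $\theta_\lambda(p)=0$. By (4),
$$\alpha_1(p)=-\lambda\,\alpha_2(p),\qquad\alpha_3(p)=(\lambda-1)\,\alpha_2(p).$$
The $\alpha_i(p)$ are not all zero, so they are all nonzero and proportional. Hence $p\in T$.

Let $Z$ be the connected component of $T$ containing $p$. By Lemma 4.1, it is a connected component of the smooth curve $|R_{31}|$. By Lemma 4.2, the support of $D_2$ is a union of components of $|R_{31}|$. Since $\alpha_2(p)\neq0$, it follows that $\alpha_2$ has no zero on $Z$.

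Along $Z$ the subbundles $L_1$ and $L_2$ coincide. So $\alpha_1/\alpha_2$ is a holomorphic function on the compact connected curve $Z$. It is constant, and its value at $p$ is $-\lambda$. Each of the finitely many components of $T$ therefore excludes at most one value of $\lambda\neq 0,1$. ∎

**Proof of Theorem A.** Suppose there were three such foliations. By Lemma 4.4, a general $\theta_\lambda$ identifies $M$ with a line subbundle of $\Omega^1_S$. Lemma 2.1 gives $M^2=0$, contradicting Lemma 4.3. ∎

**Proof of Corollary B.** (1) We use the following theorem of Kotschick [Kot, Proposition 1]; see also Hillman [Hi].

> If $S$ is an aspherical complex surface and $1\to\pi_1F\to\pi_1S\to\pi_1B\to1$ is exact, where $F$ and $B$ are closed oriented surfaces of genus at least 2, then $\pi_1S\to\pi_1B$ is induced by a holomorphic submersion $S\to B$ for some complex structure on $B$.

Suppose $E$ has a fibering and is homotopy equivalent to $S$. Then $S$ is aspherical, so every fiber subgroup of $\pi_1E\cong\pi_1S$ is the fiber subgroup of a holomorphic fibering of $S$. Distinct subgroups give distinct foliations, and Theorem A applies.

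(2) The two fiberings induce fiberings of any finite cover. These remain inequivalent, because the first fiber subgroup has infinite image in the second base group. The cover is a complex surface, so by (1) it has no other fibering.

(3) By Brunella's classification [Br], every nonsingular holomorphic foliation on a surface of general type is transversely hyperbolic. Now apply Theorem A. ∎

**Remark.** The bound of two fails if any of the following hypotheses is dropped.

- *Hyperbolicity.* The square of an elliptic curve has infinitely many submersions onto elliptic curves with different fibers.
- *Compactness.* The moduli space $\mathcal M_{0,5}$ has five forgetful maps to $\mathcal M_{0,4}$. Each is a holomorphic submersion and a smooth bundle with hyperbolic base and fiber.
- *Nonsingularity.* A general complete intersection surface of very ample divisors in a product of $k$ hyperbolic curves has at least $k$ fibrations, if singular fibers are allowed.

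## 5. The exponential upper bound

We start from Johnson's uniqueness lemma, in the form used in [Sa, Proposition 3.1].

**Lemma 5.1.** *Two fiberings of $E$ with fiber genus $g$ and base genus $h>g$ are equivalent.*

*Proof.* Let $K,K'$ be the fiber subgroups. The image of $K'$ in the genus $h$ surface group $\pi_1E/K$ is normal and is generated by $2g$ elements. A nontrivial finitely generated normal subgroup of this surface group has finite index, so it needs at least $2h$ generators. Thus the image is trivial and $K'\subset K$. By symmetry, $K=K'$. ∎

The earlier bound reaches the range $h>g$ with one cyclic cover of large degree. We instead use a tower of double covers. Each cover is chosen from the cohomology that is new at the preceding stage, which makes the losses telescope.

**Proof of the upper bounds in Theorem D.** Let $\mathcal P_0$ be a nonempty finite set of inequivalent fiberings of $E_0=E$ with fiber genus $g$. They all have the same base genus $h$, since $\chi(E)=4(g-1)(h-1)$. Put $h_k=1+2^k(h-1)$.

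We construct double covers $E_{k+1}\to E_k$ and nonempty sets $\mathcal P_k$ of inequivalent fiberings $p:E_k\to B_p$ with fiber genus $g$ and base genus $h_k$. Each member of $\mathcal P_{k+1}$ will be the pullback of a member of $\mathcal P_k$ along a double cover of its base.

*The lattices.* Suppose stage $k$ has been constructed. For $k=0$, put $\Lambda_0=H^1(E_0;\mathbb Z)$. For $k\ge1$, let $\Lambda_k\subset H^1(E_k;\mathbb Z)$ be the $(-1)$-eigenlattice of the deck involution of $E_k\to E_{k-1}$. By transfer, the ranks of these lattices are
$$s_0=b_1(E_0),\qquad s_k=b_1(E_k)-b_1(E_{k-1})\quad(k\ge1).$$

For $p\in\mathcal P_k$, put $V_p=\Lambda_k\cap p^*H^1(B_p;\mathbb Z)$. The map $p^*$ is injective, and for $k\ge1$ it is equivariant for the deck involutions of $B_p$ and $E_k$. Hence the rank of $V_p$ is
$$r_0=2h,\qquad r_k=2h_k-2h_{k-1}=2^k(h-1)\quad(k\ge1).$$

The subgroup $p^*H^1(B_p;\mathbb Z)$ consists of the homomorphisms $\pi_1E_k\to\mathbb Z$ that kill the fiber subgroup. So it is saturated in $H^1(E_k;\mathbb Z)$, meaning that the quotient is torsion-free. The eigenlattice $\Lambda_k$ is also saturated. Reduction modulo 2 therefore gives injections
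$$V_p/2V_p\hookrightarrow\Lambda_k/2\Lambda_k\hookrightarrow\operatorname{Hom}(\pi_1E_k,\mathbb Z/2).$$

*The next cover.* Each $V_p/2V_p$ has $2^{r_k}-1$ nonzero elements, and $\Lambda_k/2\Lambda_k$ has $2^{s_k}$ elements. So some nonzero class $a\in\Lambda_k/2\Lambda_k$ lies in $V_p/2V_p$ for at least a fraction $(2^{r_k}-1)2^{-s_k}$ of the $p\in\mathcal P_k$.

Let $E_{k+1}\to E_k$ be the double cover defined by $a$. For each of these $p$, the class $a$ factors through $p_*$. Thus $p$ lifts to a fibering of $E_{k+1}$ over a double cover of $B_p$, with the same fiber subgroup. Let $\mathcal P_{k+1}$ be the set of these lifts. They are pairwise inequivalent, and
$$|\mathcal P_{k+1}|\ge 2^{r_k-s_k}(1-2^{-r_k})\,|\mathcal P_k| . \tag{5}$$

*The count.* Choose $m$ with $h_{m+1}>g$. By Lemma 5.1, $|\mathcal P_{m+1}|=1$. Since $\pi_1E_m$ is generated by $2g+2h_m$ elements,
$$\sum_{k=0}^m(s_k-r_k)=b_1(E_m)-2h_m\le2g .$$
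Also $r_0\ge4$ and $r_k\ge2k$ for $k\geq 1$, so
$$\prod_{k=0}^m(1-2^{-r_k})\ge1-\frac1{16}-\sum_{k\ge1}4^{-k}>\frac12 .$$
Multiplying the inequalities (5) gives $1>2^{-2g-1}|\mathcal P_0|$. This is the first assertion of Theorem D.

If $\chi(E)\le4d$, every fibering of $E$ has $2\le g\le d+1$. Therefore
$$\operatorname{Fib}(E)<\sum_{g=2}^{d+1}2\cdot4^g<\frac{32}3\,4^d<11\cdot 4^d .\qquad∎$$

## 6. Smooth examples

We adapt the section-sum construction of [Sa, §2]. Let $B$ be a closed oriented surface of genus $h\ge2$. Call a section of a smooth surface bundle over $B$ *tangential* if its normal bundle is isomorphic to $TB$ as a real vector bundle.

A tangential section has arbitrarily small tubular neighborhoods identified, over $B$, with the open unit disc bundle of $TB$. The *section sum* of two bundles along tangential sections is formed by deleting the sections and identifying the punctured neighborhoods by
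$$v\longmapsto(1-|v|)\,v/|v| .$$
This identification commutes with the projections to $B$, and on fibers it is the connected sum.

The sum of two orientable total spaces is orientable. Orient the two summands compatibly with the sum. The two disc bundles then carry opposite orientations, so their signatures cancel. By Novikov additivity, the signature of the sum is the sum of the signatures.

### The building block

Let $\tau$ be a fixed-point-free involution of $B$, for instance the deck transformation of the orientation cover of a nonorientable surface. In $W=B\times B$, let $\Gamma_0$ be the diagonal and $\Gamma_1$ the graph of $\tau$. These are disjoint tangential sections of $q_0=\mathrm{pr}_1$.

**Lemma 6.1.** *There is a bundle projection $q_1:W\to B$, homotopic to $\mathrm{pr}_2$ and with fiber $B$, such that $q_1=\tau^j\circ q_0$ near $\Gamma_j$ for $j=0,1$.*

*Proof.* The submersions $q_0$ and $\tau^j\circ\mathrm{pr}_2$ restrict to the same diffeomorphism $\Gamma_j\to B$. Use it to view the normal bundle of $\Gamma_j$ as a bundle $\pi_j:\nu_j\to B$. Choose tubular neighborhood embeddings $e_j,e'_j:\nu_j\to W$, both inducing the identity on the normal bundle, with
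$$q_0\circ e_j=\pi_j=\tau^j\circ\mathrm{pr}_2\circ e_j' .$$
By uniqueness of tubular neighborhoods, there is a diffeomorphism $\psi$ of $W$, isotopic to the identity, with $\psi\circ e_j=e'_j$ near the zero section for $j=0,1$. Take $q_1=\mathrm{pr}_2\circ\psi$. ∎

### The lower bound in Theorem D

Take copies $W_1,\dots,W_n$ of the bundle $q_0:W\to B$. For each $i<n$, form the section sum along $\Gamma_1\subset W_i$ and $\Gamma_0\subset W_{i+1}$, using neighborhoods on which Lemma 6.1 applies. Call the resulting closed orientable 4-manifold $Y_n$.

For $\epsilon\in\{0,1\}^n$, define $p_\epsilon:Y_n\to B$ by
$$p_\epsilon=\tau^{\epsilon_1+\dots+\epsilon_{i-1}}\circ q_{\epsilon_i}\qquad\text{on the part coming from }W_i .$$
On the neck joining $W_i$ to $W_{i+1}$, both formulas equal $\tau^{\epsilon_1+\dots+\epsilon_i}\circ q_0$. So $p_\epsilon$ is a well-defined submersion, and it is a bundle by Ehresmann's theorem. Its fiber is a connected sum of $n$ copies of $B$.

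These $2^n$ fiberings are pairwise inequivalent. Indeed, suppose $\epsilon_i=0$ and $\epsilon'_i=1$. Choose a loop $\gamma$ in a fiber $\{b\}\times B\subset W_i$ that avoids $\Gamma_0\cup\Gamma_1$ and is essential in $B$. Then $p_\epsilon\circ\gamma$ is constant. On the other hand, $p_{\epsilon'}\circ\gamma$ is essential, because $q_1$ is homotopic to $\mathrm{pr}_2$. So the two fiber subgroups differ.

For $h=2$ we have $\chi(Y_n)=4(2n-1)$. Taking $n=\lceil d/2\rceil$ gives $N(d)\ge2^{d/2}$. This completes the proof of Theorem D. ∎

### Proof of Theorem E

We first find a bundle of nonzero signature with a tangential section, using the Atiyah–Kodaira construction.

Let $C$ be a curve of genus 4 with a free automorphism $\varrho$ of order 3. Let $\kappa:B_0\to C$ be the cover associated with $\pi_1C\to H_1(C;\mathbb Z/2)$. For $j=0,1,2$, let $G_j\subset B_0\times C$ be the graph of $\varrho^j\circ\kappa$. These graphs are pairwise disjoint.

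The three maps $\varrho^j\circ\kappa$ have the same degree and vanish on $H_1(B_0;\mathbb Z/2)$. By the Künneth formula, their graphs have the same homology class modulo 2. Hence there is a double cover $X_0\to B_0\times C$ branched along $G_1\cup G_2$. Both projections of $X_0$ are holomorphic fiberings, and the formula in Theorem C gives $\sigma(X_0)=-\chi(B_0)>0$.

The preimage of $G_0$ in $X_0$ is an unramified double cover of $B_0$. Let $B$ be one of its components, and put $X=X_0\times_{B_0}B$. Then $\sigma(X)>0$, since $X$ is a finite unramified cover of $X_0$. The bundle $f:X\to B$ has a tautological section. Its normal bundle is the pullback of $TC$ under the étale map $B\to C$, so the section is tangential.

Construct $Y_n$ with this base $B$. Let $E_n'$ be the section sum of $X$ and $Y_n$ along this section and the unused section $\Gamma_0\subset W_1$. Every $p_\epsilon$ equals $q_0$ near that copy of $\Gamma_0$, so it extends by $f$ to a fibering of $E_n'$. The same loops $\gamma$ show that these $2^n$ fiberings are pairwise inequivalent.

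The base $B$ does not depend on $n$, and the fiber genus is linear in $n$, so $\chi(E_n')=O(n)$. Orient $E_n'$ compatibly with $X$. Each $W_i$ has signature zero, so $\sigma(E_n')=\sigma(X)>0$. ∎
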